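\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\D{\partial}
\def\Si{\Sigma}
\def\eps{\varepsilon}

\begin{document}

\title{Conformally flat 3- and 4-manifolds\\ with prescribed dense holonomy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Let $M$ be a closed oriented manifold of dimension 3 or 4. We prove that a representation of $\pi_1(M)$ with dense image in the Moebius group is the holonomy of a flat conformal structure on $M$ itself, unless characteristic classes forbid it. In particular, the product of two closed orientable hyperbolic surfaces carries a conformally flat metric.
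\end{abstract}

\tableofcontents

\section{Introduction}

Let $G=SO_0(n+1,1)$ be the group of orientation-preserving Moebius transformations of $S^n$. A representation $\rho:\pi_1(M)\to G$ defines a flat $S^n$-bundle over $M$. This is the sphere bundle of a vector bundle $\xi_\rho$ of rank $n+1$, and we put $w_2(\rho)=w_2(\xi_\rho)$. Our main result is

\begin{thm}\label{main}
Let $M$ be a closed connected oriented smooth manifold of dimension $n\in\{3,4\}$, and let $\rho:\pi_1(M)\to G$ have dense image. Then $\rho$ is the holonomy of a flat conformal structure on $M$ if and only if $w_2(\rho)=w_2(M)$ and, when $n=4$, the signature of $M$ is zero.
\end{thm}

For $n=3$ the condition says that $\rho$ lifts to $Spin(4,1)$. The model for this statement is a theorem of Gallo, Kapovich and Marden \cite{GKM}:

\begin{thm}
A representation in $PSL(2,\C)$ of the fundamental group of a closed oriented surface of genus $\ge2$ is the holonomy of a complex-projective structure if and only if it is nonelementary and lifts to $SL(2,\C)$.
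\end{thm}

The general existence theorems known in dimensions 3 and 4 either change the manifold or allow singularities. Kapovich \cite{K} proved that for every closed spin 4-manifold $M$ some connected sum $M\# N$ is conformally flat. His $N$ comes from a reflection group which depends on $M$. Hwang \cite{H} proved the analogous statement for 3-manifolds, and Luo \cite{L} constructed structures with cone singularities on all closed orientable 3-manifolds. In Theorem \ref{main} the manifold is fixed in advance, and this gives:

\begin{cor}\label{four}
A closed connected spin 4-manifold of signature zero is conformally flat if its fundamental group maps onto the free group $F_2$. In particular, the following manifolds are conformally flat:

(1) $M\#2(S^1\times S^3)$, for every closed connected spin 4-manifold $M$ of signature zero;

(2) the product of two closed orientable surfaces, one of which has genus $\ge 2$.
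\end{cor}

Thus in Kapovich's theorem one can take $N$ to be the sum of two copies of $S^1\times S^3$ and $|\sigma(M)|/16$ suitably oriented K3 surfaces. The number two is optimal: by Kuiper's theorem on abelian fundamental groups \cite{Ku}, $(S^2\times S^2)\#(S^1\times S^3)$ is not conformally flat. The same example shows that some hypothesis on the image of $\rho$ is needed. Kalafat and Kelek\c{c}i \cite{KK} studied whether products of hyperbolic surfaces are conformally flat, and ruled out structures arising from discrete faithful representations.

\begin{cor}\label{three}
Let $M_1,M_2$ be closed connected orientable 3-manifolds, neither of which is $S^3$ or a connected sum of copies of $\R P^3$. Then $M_1\# M_2$ is conformally flat.
\end{cor}

This applies, for instance, to Nil- and Sol-manifolds, which are not conformally flat themselves \cite{G}.

Here is the plan of the proof. Immersion theory gives a structure outside finitely many balls, or holes. We reduce the holes to finitely many models, as Borman, Eliashberg and Murphy \cite{BEM} do in contact topology, and string them on tubes made of finitely many types of segments. We then construct one compact conformally flat manifold $V$ with the following property: if a segment is attached to $V$, the union can be refilled, without holes, so that it contains a new copy of $V$ at the far end of the segment. Repeating this removes all holes along a tube. The construction of $V$ rests on a conformally flat product $Y\times S^1$, which we obtain from the reflection groups of \cite{K}. The group $\pi_1(V)$ is free, so the density of $\rho$ allows us to place a small deformation of $V$ inside $M$. To make this group free we must cut $Y$ open, and the cut creates new holes at each step. The last point is to show that $V$ removes holes faster than it creates them. In dimension 4 this uses Agol's virtual fibering theorem \cite{A}.

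\begin{question}
Let $n\ge5$, let $\rho$ have dense image, and suppose that $\xi_\rho\cong TM\oplus\R$. Is $\rho$ the holonomy of a flat conformal structure on $M$?
\end{question}

Our proof does not reach these dimensions, since it needs both the reflection groups and virtual fibering.

\section{Definitions and notation}

Throughout, $n$ is 3 or 4. Manifolds are oriented and may have corners. Each is regarded as a subset of a slightly larger open manifold, and ``along $L$'' means ``on some neighborhood of $L$''. Immersions between $n$-manifolds preserve orientation. We cut and paste in the piecewise smooth category, which in these dimensions is equivalent to the smooth one. We write $D$ for the closed unit ball in $\R^{n-1}$, put $C=D\times[0,1]\subset\R^n\subset S^n$, and let $\tau(x,t)=(x,t+1)$.

\begin{defn}
A {\em formal structure} on an $n$-manifold $X$ consists of a flat $S^n$-bundle with group $G$, a section $s$, and an orientation-preserving isomorphism from $TX$ to the vertical tangent bundle along $s$. It is {\em genuine} where this isomorphism is the covariant derivative of $s$. A {\em structure} is a formal structure which is genuine everywhere. A {\em structure with holes} is one which is genuine except inside finitely many disjoint balls in the interior of $X$.
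\end{defn}

A structure is the same thing as a developing map together with its holonomy, that is, a flat conformal structure. The formal structures with a given flat bundle are the sections of a bundle whose fiber $\Phi$ is the space of oriented frames on $S^n$. Since $\Phi\simeq SO(n+1)$, the group $\pi_1(\Phi)=\Z/2$ is generated by a full turn of a frame, $\pi_2(\Phi)=0$, and $\pi_3(\Phi)=\Z$ when $n=4$.

\begin{lem}\label{formal}
The conditions of Theorem \ref{main} hold if and only if $M$ has a formal structure with holonomy $\rho$.
\end{lem}
\begin{proof}
Up to homotopy, a formal structure is an isomorphism $TM\oplus\R\cong\xi_\rho$. Oriented bundles of rank $n+1$ over $M$ are determined by $w_2$ if $n=3$, and by $w_2$ and $p_1$ if $n=4$ \cite{DW}. In the latter case $p_1(\xi_\rho)=0$, because $\xi_\rho\oplus\R$ is flat, while $p_1(M)$ is three times the signature.
\end{proof}

This proves the necessity in Theorem \ref{main}. The next lemma follows by applying the Smale--Hirsch theorem \cite{EM} to the simplices of an $(n-1)$-skeleton, one at a time.

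\begin{lem}\label{hirsch}
A formal structure on a compact manifold $X$ which is genuine along a subpolyhedron $L$ is homotopic rel $L$ to a structure with holes. The holes may be chosen to miss finitely many given hypersurfaces. If $X\setminus L$ is connected, they may instead be merged into one.
\end{lem}

We also use the following form of the inverse function theorem.

\begin{lem}\label{open}
Let $f$ be an immersion of a compact $n$-manifold $X$ in $S^n$, and let $L\subset {\rm int}\,X$ be compact. If $f_1,f_2$ are sufficiently $C^1$-close to $f$, then $f_2=f_1\circ h$ along $L$, where $h$ is a diffeomorphism of $X$ close to the identity. The germ of $h$ along $L$ is unique.
\end{lem}

Finally, we need the relative form of Eliashberg's folding theorem \cite[Theorem 2.2]{E}. Let $X$ be a compact connected $n$-manifold and let $p:X\to\R^n$ be a map whose only singularity is a fold along a nonempty properly embedded hypersurface $S$. Let $f$ be a map to $S^n$, defined along $\D X$, whose only singularity is a fold along $S$. Suppose that $df$ extends over $X$ as $F\circ dp$, where $F:X\times\R^n\to TS^n$ is a fiberwise isomorphism. Then $f$ extends to a map $X\to S^n$ whose only singularity is a fold along $S$.

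\begin{lem}\label{common}
Let $f_1,\dots,f_r$ be immersions into $S^n$, defined along $\D C$, which extend formally over $C$ and agree along $(\D D\times[0,1])\cup(D\times1)$. Then they extend to immersions along $D\times[0,\frac12]$ which agree along $D\times\frac12$. The resulting immersion along the boundary of $D\times[\frac12,1]$ extends formally over this cylinder.
\end{lem}
\begin{proof}
Let $r=2$. The upper half of $C$ deformation retracts to its intersection with $\D C$, so we may assume that the formal extensions agree along it. Put $X=D\times[-1,1]$ and $p(x,u)=(x,(1-u^2)/2)$. Along $\D X$ define $f=f_1\circ p$ for $u\le0$ and $f=f_2\circ p$ for $u\ge0$, and extend $f$ by the folding theorem. After an isotopy rel $\D X$, the involution which exchanges the two sheets near the fold is $u\mapsto-u$. Then $f$ factors through $p$ on each half of $X$, and the two factors are the required immersions.

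For $r>2$, first make $f_1,\dots,f_{r-1}$ agree at the level $\frac14$. Extend $f_r$ to this level by using the pair $(f_r,f_r)$, and apply the case $r=2$ above it. The last assertion holds because the obstruction in $\pi_{n-1}(\Phi)$ is additive.
\end{proof}

\section{Holes and chains}

\begin{prop}\label{holes}
There are a ball $B_0$, a closed collar $N_0$ of its boundary, and a finite set $\mathcal H$ of immersions $N_0\to S^n$, each extending formally over $B_0$, with the following property. Every structure with holes can be changed inside its holes so that the new holes lie in disjoint copies of $B_0$, miss $N_0$, and the structure on each copy of $N_0$ is given by a member of $\mathcal H$.
\end{prop}
\begin{proof}
Put $\mu=20^{n-1}$. Choose smooth functions $\chi_1,\chi_2,\chi_3$ with values in $[0,1]$ as follows: $\chi_1$ equals 1 on $3D$ and is supported inside $4D$; $\chi_2$ equals 1 on $\frac12D$ and is supported inside $D$; $\chi_3$ rises from 0 to 1 inside $(\frac13,\frac23)$. Let
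$$
\omega(x,t)=\frac{t}{2\mu}\,\chi_1(x)-2\chi_2(x)\chi_3(t).
$$

Consider an immersion $f:S^{n-1}\to S^n$, and let $\Psi(y,z)$ be its normal exponential map. For small $r$ take a maximal $r/2$-separated set $y_1,\dots,y_k$ in the induced metric. The balls of radius $r/2$ about these points cover $S^{n-1}$, and those of radius $4r$ have multiplicity at most $\mu$. Let $x=\exp_{y_i}^{-1}(y)/r$ be the rescaled coordinate at $y_i$. For $0<\delta\ll r/k$ put
$$
\omega_i(y,t)=r\,\omega(x,t)+\delta t,\qquad h_i=\sum_{j\le i}\omega_j(\cdot,1),
$$
where the first term of $\omega_i$ is extended by zero. The $i$-th {\em layer} is $S^{n-1}\times[0,1]$ with the map
$$
(y,t)\mapsto\Psi\big(y,\,h_{i-1}(y)+\omega_i(y,t)\big).
$$
This map is an immersion outside $\{|x|\le1\}\times[\frac13,\frac23]$. Replacing $\D_t\omega_i$ by a positive function extends it formally over this set, so each layer is a structure with one hole.

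Consecutive layers fit together, and $h_k\le-2r+r/2+k\delta<0$. One more layer, made of normal segments, therefore leads from the graph of $h_k$ forward to $f$. We obtain a structure with holes on $S^{n-1}\times[0,1]$ whose developing map is $f$ on both ends. By perturbing it near the ends, we can pass from $f'$ to $f''$ for any $f',f''$ sufficiently close to $f$.

Now consider a hole. Since the structure extends formally over it, the developing map of its boundary is joined by a regular homotopy $F_t$ to the boundary of a round ball. By compactness, finitely many of the above products lead from $F_0$ to $F_1$. We fill the hole with these products and the round ball.

It remains to bound the geometry of the new holes. On $3D\times[0,1]$, after a Moebius normalization, the map of a layer is $C^1$-close to
$$
(x,t)\mapsto(x,\,h(x)+\omega(x,t)),\qquad h=h_{i-1}/r,
$$
with an error tending to zero with $r$ and $\delta/r$. The $C^2$-norm of $h$ is bounded in terms of $n$ alone. These model maps form a $C^1$-precompact family, and all have the Jacobian $\D_t\omega$. Let $B_0$ be a ball inside $3D\times[0,1]$ whose interior contains $2D\times[\frac14,\frac34]$, and let $N_0$ be a thin collar. By Lemma \ref{open}, a sufficiently dense finite subset of the family serves as $\mathcal H$.
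\end{proof}

We call $\frac12D\times[\frac14,\frac34]$ the {\em core} of $2D\times[0,1]$, and denote the closure of its complement by $\mathcal N$.

\begin{defn}
A {\em block} is an immersion $b:\mathcal N\to S^n$ which extends formally over the core, is the identity for $t\le\frac18$, and equals $g_b\tau^{-1}$ for $t\ge\frac78$, where $g_b\in G$. The element $g_b$ is the {\em displacement} of $b$.
\end{defn}

We fix a finite set $\mathcal B$ consisting of the following blocks.
\begin{itemize}
\item The identity.
\item The restriction of an embedding $b_-:2D\times[0,1]\to2D\times[0,\frac12]$ of the form $(x,t)\mapsto(r(t)x,z(t))$, with displacement $g(x,t)=(x/2,(t+1)/2)$. The images of $g^ib_-$, $i\ge0$, form a {\em spike} which tapers to the point $(0,1)$.
\item The block $b_-$ run backwards.
\item One block for each $w\in\mathcal H$. To define it, embed $2D\times[-1,2]$ inside $B_0$ so that the image of the core contains $B_0\setminus N_0$, and so that the composition with $w$ is Moebius for $t\le\frac18$ and for $t\ge\frac78$. Normalize this composition by an element of $G$.
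\end{itemize}
Each $b\in\mathcal B$ belongs to a continuous family of blocks $b^g$ with displacement $g$, where $g$ is close to $g_b$. We fix these families.

\begin{defn}
An {\em $\eta$-chain of length $N$} in a structure with holes is an embedding $e$ of $2D\times[0,N]$ such that, for $0\le i<N$, the structure is genuine on $e\tau^i(\mathcal N)$, and its pull-back to $\mathcal N$ has a developing map within $C^1$-distance $\eta$ of a member of $\mathcal B$.
\end{defn}

An {\em entrance} is a conformal embedding of $2D\times[0,1]$ in $X$ which misses the holes and meets $\D X$ at most in the level $t=0$. An {\em exit} is such an embedding of $2D\times[-1,0]$.

\begin{lem}\label{chains}
Let $X$ be a compact connected manifold carrying a structure with holes and a nonempty finite collection of disjoint entrances and exits, matched in pairs. Let $\eta>0$. After a change inside the holes, the pairs can be joined by disjoint $\eta$-chains which agree with the entrances and exits near their ends and whose cores contain all the holes.
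\end{lem}
\begin{proof}
Apply Proposition \ref{holes}. Each hole now lies in the core of a block from $\mathcal B$, which has a conformal cylinder at either end. Put a spike in each of these cylinders and in each entrance and exit. Join the tips of the spikes, in the order in which the chains are to visit them, by disjoint arcs which continue the axes.

For each arc choose an embedding $\phi$ of a neighborhood of $0\times[0,1]\subset\R^n$ onto a neighborhood of the arc. We require that $d\phi$ be conformal on the axis, and that near its ends $\phi$ agree with translates of the charts of the two cylinders. Let $\eps=2^{-j}$. Stop every spike after $j$ blocks and insert the pieces
$$
\phi\big(2\eps D\times[i\eps,(i+1)\eps]\big),\qquad -1\le i\le 2^j.
$$
After normalization these converge to the identity block as $j\to\infty$, uniformly in $i$.
\end{proof}

The next lemma replaces approximate blocks by exact ones, and tolerates small changes in their displacements.

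\begin{lem}\label{round}
There are $\eta>0$, blocks $b_1,\dots,b_r$ from the families $b^g$, and neighborhoods $O_j$ of their displacements $g_j$, with the following property. Choose any $g_j'\in O_j$, and let $b_j'$ be the block with displacement $g'_j$ in the family of $b_j$. Let $e$ be an $\eta$-chain of length $N+1$ which is conformal near $t=0$. Then there is an embedding $e'$ of $D\times[0,N]$ in the image of $e$ which agrees with $e$ along $D\times0$, covers the first $N$ cores, and pulls back the structure along each $\tau^i(\D C)$ to that of one of the blocks $b_j'$.
\end{lem}
\begin{proof}
Take small open neighborhoods $U'\Subset U$ of $1\in G$. By compactness, for each $b\in\mathcal B$ there is a finite subset of $\bar U^{-1}g_b$ such that, for every $u\in\bar U$, one of its elements $g$ satisfies $g_b^{-1}ug\in U'$. Let $b_1,\dots,b_r$ be the corresponding blocks $b^g$.

The union of the sets $\tau^i(\mathcal N)$ is simply connected. On $\tau^i(\mathcal N)$ its developing map is close to $p_ib\tau^{-i}$, for some $b\in\mathcal B$ and $p_i\in G$. We take $p_0$ to be the developing map near $t=0$. Then $p_{i+1}=p_ig_bv_i$, where $v_i\to1$ uniformly as $\eta\to0$.

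Put $u_0=1$. Given $u_i\in U$, choose $b_j$ in the family of $b$ with $g_b^{-1}u_ig_j\in U'$, and set
$$
u_{i+1}=v_i^{-1}g_b^{-1}u_ig'_j.
$$
If $\eta$ and the $O_j$ are small, then $u_{i+1}\in U$. Since $p_iu_ig_j'=p_{i+1}u_{i+1}$, the maps $p_iu_ib_j'\tau^{-i}$ fit together. In each normalized chart they are uniformly close to the developing map. Lemma \ref{open}, with its uniqueness assertion, gives a map $h$ close to the identity such that $e'=e\circ h$ has the required properties.
\end{proof}

The number $\eta$ and the blocks $b_1,\dots,b_r$ are fixed from now on.

\section{Reflection groups and structures on $Y\times S^1$}

We first cover a sphere of codimension 2 by balls whose inversions generate a discrete group. The idea of doing this on a cubulation, and the type of ball configuration we use, come from \cite{K}. Cubical models of knots are constructed in \cite{BHV}. We need a piecewise smooth isotopy with small support, so we include a proof.

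\begin{lem}\label{cubes}
Let $K\subset\R^n$ be a smoothly embedded $(n-2)$-sphere. There is an ambient isotopy, supported in any given neighborhood of $K$, which takes $K$ to a subcomplex of a fine standard cubulation.
\end{lem}
\begin{proof}
This is clear for $n=3$. Let $n=4$. The normal bundle of $K$ is trivial. By the local compression theorem \cite{RS2}, after a $C^0$-small isotopy the projection $K\to\R^3$ is an immersion. Extend it to an immersion of $\Omega=K\times(-1,1)$ which is so thin that, for some function $\zeta$, the set $\{(y,z):y\in\Omega,\ |z-\zeta(y)|<\eps\}$ embeds as a small neighborhood of $K$.

Tile $\R^3$ by unit cubes centered at the points of the lattice with basis $(1,0,0)$, $(-\frac12,1,0)$, $(-\frac14,-\frac12,1)$. Two tiles meet exactly when their centers differ, up to sign, by a sum of distinct basis vectors. Hence the tiling is dual to the Freudenthal triangulation of this lattice. Shrink the tiling and pull it back to $\Omega$. Let $u$ be the coordinate on $(-1,1)$; we may assume that it is nonzero at all centers. The linear interpolation of $u$ is $C^1$-close to $u$, so its zero set is a sphere. This sphere is homeomorphic to the surface $K_1$ which separates the tiles with $u<0$ at the center from the others. Thus $K_1$ is a cubical sphere which separates the ends of $\Omega$, and it is isotopic in $\Omega$ to $K\times0$. Accordingly, $K$ is isotopic to the graph of $\zeta$ over $K_1$.

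Take closely spaced rational numbers $t_j$. In a fine subdivision of $K_1$ choose cubical subsurfaces $S_j$ with $\{\zeta\le t_j\}\subset S_j\subset\{\zeta<t_{j+1}\}$. The union of the sets $(S_j\setminus S_{j-1})\times t_j$ and $\D S_j\times[t_j,t_{j+1}]$ is a cubical surface. It is isotopic to the graph inside the bicollared 3-manifold $K_1\times\R$, by an isotopy which stays near the graph.
\end{proof}

Subdivide the cubulation once more, so that vertices of $K$ which are adjacent in the cubulation are adjacent in $K$, and scale the edges to unit length.

\begin{lem}\label{balls}
There are finitely many closed round balls such that:

(1) Any two of them are disjoint or meet at the exterior angle $\pi/2$ or $\pi/3$. Their nerve is a flag triangulation of $K$ with vertices at the centers.

(2) Their union is a normal block bundle of $K$ over the dual cell decomposition. The block over the cell dual to a vertex meets the boundary of the union in the part which lies on the corresponding sphere.
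\end{lem}
\begin{proof}
Place a ball of radius $1/\sqrt3$ at each vertex. Adjacent balls meet at the angle $\pi/3$, and the others are disjoint. For $n=3$ these are all the balls. For $n=4$ put
$$
y=\tfrac{\sqrt7}2-1\approx0.323,\quad r_1=\sqrt{y^2-\tfrac1{12}}\approx0.145,\quad r_2=\sqrt{(\tfrac12-y)^2-r_1^2}\approx0.102.
$$
In each square $[0,1]^2$ of $K$ add four balls of radius $r_1$, centered at $(\frac12,y)$ and its images under the rotations of the square, and one ball of radius $r_2$ at the center. A ball of radius $r_1$ is orthogonal to the two nearest vertex balls and to the central ball. It meets its two neighbors at the angle $\pi/3$, since $2(\frac12-y)^2=3r_1^2$. The listed values show that the remaining pairs within a square are disjoint. Added balls in different squares are disjoint because $2r_1<y$. They miss the balls at vertices outside their own square because $r_1+1/\sqrt3<1$. So the nerve divides each square into twelve triangles.

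Assign each point of the union to the ball with respect to which it has the least power. The resulting closed cells and their intersections are convex. The radical center of each triangle lies inside the triangle and inside its three balls. Hence these convex sets meet $K$ in the dual cells, and each such pair is a cone. The pairs are unknotted because $K$ is locally flat. This gives (2).
\end{proof}

Let $K$ now be a round $(n-2)$-sphere, $\Delta_0$ a round $(n-1)$-disk bounded by $K$, and $R_\theta$ the rotation about $K$. Fix a closed ball $D_1$ inside $\Delta_0$ and put $c=\D D_1$. The {\em standard structure} on $D_1\times\R$ has the developing map $(x,t)\mapsto R_{4\pi t}(x)$. It descends to $D_1\times S^1$, where $S^1=\R/\Z$, and extends to the double cover of $S^n$ branched along $K$.

Consider a structure on a product $Y\times S^1$ whose flat bundle is pulled back from $Y$. It can be viewed as a loop of formal structures over $Y\times0$. We call it {\em untwisted over} $L\subset Y$ if the restriction of this loop to $L$ is contractible. The standard structure is untwisted, since the loop $R_{4\pi t}$ is contractible in $G$.

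A {\em port} of a manifold $X$ with a formal structure is a subset of $\D X$ whose neighborhood is identified with a neighborhood of $c\times[0,1]$ in $D_1\times[0,1]$, with the standard structure.

\begin{prop}\label{plug}
Let $X_0,\dots,X_r$ be compact connected $n$-manifolds with formal structures which are genuine along the boundary. Suppose that each has a nonempty finite set of disjoint ports. Then there are a closed connected $(n-1)$-manifold $Y\supset D_1$ and a structure on $Y\times S^1$, with flat bundle pulled back from $Y$, such that:

(1) Each $X_j$ has a structure, with the given flat bundle, which agrees with the given one along the closure of the complement of the ports in $\D X_j$, and agrees with the structure of $Y\times S^1$ along each port $c\times[0,1]$.

(2) $Y$ is obtained from a closed hyperbolic manifold $Y_0$ by replacing finitely many balls by copies of $D\#2(S^1\times S^{n-2})$, one of which contains $D_1$.

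(3) Let $Y^\circ$ be the complement of these copies. The structure is untwisted over each subpolyhedron of $Y^\circ$ of dimension $\le n-2$ whose second integral cohomology is torsion-free.
\end{prop}
\begin{proof}
{\em Step 1: a common hole.} Apply Lemma \ref{hirsch} to each $X_j$. Fix a small disk in $c\times(0,1)$. At every port choose a ball in $X_j$ which meets $\D X_j$ exactly in this disk, so that the balls are disjoint and together contain all the holes. Choose one more such ball in $D_1\times(0,1)$.

By Lemma \ref{common} we can fill all these balls genuinely, except for a smaller ball $B'$ adjacent to the port, so that the structure along $\D B'$ is the same in every case. In particular we get a structure along the closure $N$ of $(D_1\times S^1)\setminus B'$. To prove (1) it suffices to extend this structure from $N$ to $Y\times S^1$, since its restriction to $B'$ then fills all the remaining holes in the $X_j$.

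\smallskip
{\em Step 2: a branched structure with one hole.} Let $\Pi=\Delta_0\#2(S^1\times S^{n-2})$, the sums being taken away from $D_1$, and let
$$
Z=\D(\Pi\times D^2)=(\Pi\times S^1)\cup(K\times D^2).
$$
Choose coordinates on $S^n$ and a closed ray $R$ from $0$ to $\infty$ which misses $K$. Let $\lambda(x)=x/2$, and take $g\in G$ with $gR\cap R=\emptyset$. Give $\Pi$, and hence $Z$, the flat bundle with holonomy $\lambda$ and $g$ along the circle factors of the two summands.

The formal structure given by the branched cover at $t=0$ extends over these summands, because $w_2$ vanishes on them and $\pi_2(\Phi)=0$. As the standard structure is untwisted, we get a formal structure on $Z\setminus K$ which is the given one along $N$ and is the double branched cover near $K$.

Let $J$ be an arc which leaves $K$ normally at a point $p$, runs to a point $q\in R\setminus\{0,\infty\}$, and then follows $R$ to $0$, with no other intersections with $K\cup R$. We prescribe the structure along the following graph in $Z\setminus N$:
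\begin{itemize}
\item an arc $\alpha'$ from $p$ which develops homeomorphically onto $J$;
\item an arc $\alpha$ from $p$, in the other sheet, which develops onto the part of $J$ from $p$ to $q$;
\item a loop $\ell$ at the end of $\alpha$, with holonomy $\lambda$, which develops onto $[q,\lambda q]$.
\end{itemize}
With suitable normal framings this is compatible with the formal structure. Lemma \ref{hirsch} extends it to a structure on $Z\setminus K$ with a single hole $B$.

\smallskip
{\em Step 3: removing the hole by moving $K$.} Let $F_t$ be the regular homotopy used for $B$ in the proof of Proposition \ref{holes}. Join the base point of $\ell$ to points $y_1,y_2\in\D B$ by arcs $\beta_1,\beta_2$ which differ by the generator with holonomy $g$. Develop, starting from $B$, backwards along $\beta_\nu$. Let $E_\nu\subset S^n$ be the union of the track $\{F_t(y_\nu)\}$, the image of $\beta_\nu$, and the translate of $R$ which contains the image of $\ell$. The two translates of $R$ are disjoint. Since $n\ge3$, general position gives $E_1\cap E_2=\emptyset$.

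Subdivide $B$ into layers as in Proposition \ref{holes}, at scales much smaller than the distance between $E_1$ and $E_2$. Near one of the new holes the layer has the form $(x,t)\mapsto(x,w(x,t))$ in the coordinates $(x,z)$ given by $\Psi$. Choose functions $\zeta_-\le\zeta_+$ on $2D$, of the same order of magnitude as $w$, with
$$
\zeta_+>w(\cdot,\tfrac14),\qquad \zeta_-<w(\cdot,\tfrac34),\qquad \zeta_\pm=w(\cdot,\tfrac12)\ \hbox{ for }|x|\ge\tfrac32 .
$$
Replace $2D\times[\frac14,\frac34]$ by the region $\{w(x,\frac14)\le z\le\zeta_+(x)\}$, attached below, and the region $\{\zeta_-(x)\le z\le w(x,\frac34)\}$, attached above. The hole has become a slit with the rim $\D(2D)\times\frac12$. Its lips develop onto the two faces of the {\em lens} $\Lambda=\{\zeta_-\le z\le\zeta_+\}$, and the exterior of $\Lambda$ fits onto them.

Each lens is far from one of the sets $E_\nu$. We construct an arc from the base point of $\ell$ to the rim whose development meets $\Lambda$ only at its end. First follow $\beta_\nu$. Then cross the earlier layers near $y_\nu$, going around their holes; so far the development is close to $E_\nu$. Finally travel in the level $t=\frac12$ of the layer in question, and reach the rim from outside. This last part can avoid the other components of the preimage of $\Lambda$, since they lie in small disjoint disks in $S^{n-1}$.

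Precede the $i$-th such arc by $\alpha\ell^{m_i}$, and now develop starting from $p$. The path follows $J$ up to $\lambda^{m_i}q$. The rest of the path and the lens form the image under $\lambda^{m_i}$ of a fixed compact set, which we may assume to miss $0$ and $\infty$. The lens misses $R$. If the $m_i$ are large and far apart, these images are disjoint and very close to $0$. A small perturbation makes the paths embedded and disjoint, both in $Z$ and in $S^n$, with distinct initial points on $K$.

Thicken each path to a thin band $D^{n-2}\times[0,1]$ from $K$ to the rim. The developed band and lens lie near $J$, so they have a second lift near $\alpha'$. Cut $Z$ along both lifts of the band, remove the second lift of the lens, and reglue the lips crosswise. This closes the slit. The cone angle becomes $2\pi$ along the disk where the band met $K$, and $4\pi$ along the sides of the band and the rest of the rim.

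In the absence of a hole, this is the usual operation of moving a branch locus (compare \cite{CDF} for surfaces). It replaces the double cover of a ball branched along an unknotted disk by the double cover branched along an isotopic disk. The gluing pattern is the same in our case, so the pair $(Z,K)$ is unchanged up to a diffeomorphism fixing $N$. Thus $Z\setminus K$ now has a structure without holes, and a neighborhood of $K$ is the double branched cover of a tubular neighborhood of an embedded sphere in $\R^n$.

\smallskip
{\em Step 4: reflections.} Apply Lemmas \ref{cubes} and \ref{balls} to this sphere, inside its tubular neighborhood. Remove the preimage of the open balls from the neighborhood of $K$. By uniqueness of normal block bundles \cite{RS1}, what remains is $\Pi\times S^1$, with faces $\Pi_i\times S^1$, where the $\Pi_i$ are the dual cells in $\D\Pi$. The identification is the identity along $N$. The faces develop into round spheres and meet at the angles $\pi/2$ and $\pi/3$.

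By Poincar\'e's polyhedron theorem the inversions in these spheres generate a discrete Coxeter group $W$. Let $W_0$ be a torsion-free orientation-preserving normal subgroup of finite index. As in \cite{D}, glue copies of $\Pi$ indexed by $W/W_0$ along their faces. This gives a closed oriented manifold $Y$, and the structure extends by reflection to $Y\times S^1$. Its holonomy along $S^1$ is trivial, since this is so in $N$. We have proved (1).

Let $Y_0$ be the result of the same gluing with $\Delta_0$ in place of $\Pi$. It is aspherical, with fundamental group $W_0$ \cite{D}. No two of our spheres are tangent, and three pairwise intersecting ones generate a finite group. So $W$ is convex cocompact, hence word-hyperbolic. Therefore $Y_0$ is hyperbolic; for $n=4$ we use geometrization here. This proves (2).

The loop of formal structures is contractible over a point of $D_1$, hence over every point of $Y$. Since $\pi_2(\Phi)=0$, this proves (3) for $n=3$. For $n=4$ the only obstruction over a 2-complex is the restriction of a class $o\in H^2(Y;\pi_3(\Phi))$. The group $W/W_0$ preserves the structure and the coordinate $t$. By naturality, all the generating reflections multiply $o$ by one and the same sign. Thus the evaluation of $o$ factors through $H_2(\Pi;{\mathbb Q})$ or $H_2(\Pi,\D\Pi;{\mathbb Q})$, according to this sign. Cycles in $Y^\circ$ lie over a collar of $\D\Pi$, and so map to zero in both groups. Hence $o$ is a torsion class on $Y^\circ$, and (3) follows.
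\end{proof}

\section{A manifold which absorbs chains}\label{absorb}

Let $A$ be the connected sum of $S^{n-2}\times[0,1]$ with $r$ copies of $S^1\times S^{n-2}$, and identify one of its boundary components with $c$. Give $A$ the flat bundle whose holonomy along the $j$-th circle factor $\gamma_j$ is the displacement $g_j$ of $b_j$. Put $H=A\times[0,1]$.

Choose a disk in $A\times1$, at the base point, and call it the {\em mouth}. Introducing a corner along its boundary, we identify its neighborhood in $H$ with a neighborhood of $D\times0$ in the cone $\{|x|-1\le t\le0\}\subset\R^n$. As in Step 2 above, $H$ has a formal structure $\sigma$ for which $c\times[0,1]$ is a port and which is the inclusion $\R^n\subset S^n$ along the mouth. By Lemma \ref{hirsch} we may take $\sigma$ to be genuine along $\D H$. Put $X_0=H$.

For $1\le j\le r$ let $H_j=H\cup C$, with $C$ attached along the mouth. Reparametrize the port of $H_j$ as $c\times[-1,2]$. Move $H$ inside $H_j$ by the following isotopy. The mouth travels once around $\gamma_j$ in $A\times1$, and then through $C$ to $D\times1$. The port contracts to its middle third $c\times[0,1]$. The rest of $\D H$ is pushed into the interior. Let $\iota_j:H\to H_j$ be the final embedding; it equals $\tau$ along the mouth.

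The closure $X_j$ of $H_j\setminus\iota_j(H)$ is connected. We define a structure along $\D X_j$ by taking:
\begin{itemize}
\item $\sigma$ along the part of $\D H$ outside the port and the mouth;
\item the block $b_j$ along the side of $C$;
\item the standard structure along the two ports $c\times[-1,0]$ and $c\times[1,2]$;
\item $\iota_{j*}\sigma$ along the rest, the flat bundles being identified by the isotopy.
\end{itemize}
The second and fourth of these agree along $\D D\times1$, because the holonomy along $\gamma_j$ is $g_j$.

\begin{lem}
The isotopy can be chosen so that this structure extends formally over $X_j$.
\end{lem}
\begin{proof}
The standard structure is untwisted. So we may replace it, on all three periods at once, by a formal structure independent of $t$. Then $\sigma$ and a formal extension of $b_j$ define a formal structure $\sigma_j$ on $H_j$. The isotopy gives a homotopy from $\sigma$ to $\iota_j^*\sigma_j$. Along the port this homotopy only rescales $\D_t$. Along the mouth it is a loop, which we can make contractible by letting the mouth perform an additional full turn if necessary. Hence $\sigma_j$ is homotopic rel $\D H_j$ to a formal structure which equals $\iota_{j*}\sigma$ on $\iota_j(H)$.
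\end{proof}

Apply Proposition \ref{plug} to $X_0,\dots,X_r$, and fix the resulting structures on these manifolds and on $Y\times S^1$.

Let $Q$ be a compact connected submanifold of codimension zero in a covering space $\tilde Y$ of $Y$, with nonempty boundary $\Si$, and choose $k$ lifts of $D_1$ in its interior. Let $P$ be the complement of their interiors in $Q$. Let $E$ be the union of $P$ with $k$ copies of $A$, attached along $c$. Then
$$
V=E\times[0,1]=(P\times[0,1])\cup H\cup\dots\cup H
$$
carries a structure and has $k$ mouths. Let $\sigma_N$ be the structure along $\D V$ obtained from this one by letting the side $\Si\times[0,1]$ run through $2N+1$ periods of $\tilde Y\times\R$ instead of one.

\begin{prop}\label{eat}
Attach a cylinder $D\times[0,N]$ to each mouth of $V$, and assign to each cylinder a sequence of $N$ blocks from $b_1,\dots,b_r$. The resulting manifold has a structure, without holes, which agrees with $\sigma_N$ along the part of $\D V$ outside the mouths, and with the blocks along the sides and tops of the cylinders.
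\end{prop}
\begin{proof}
Let $N=1$, with blocks $b_{j_1},\dots,b_{j_k}$. The manifold is
$$
(P\times[-1,2])\cup H_{j_1}\cup\dots\cup H_{j_k}.
$$
Use the periodic structure on $P\times[-1,2]$, the structure of $X_0$ on each $\iota_j(H)$, and that of $X_j$ on the rest of $H_j$. These fit together by Proposition \ref{plug}(1). The union of $P\times[0,1]$ and the sets $\iota_j(H)$ is a copy of $V$ whose mouths are the tops of the cylinders. For $N>1$ replace this copy by the manifold given, inductively, by the remaining $N-1$ blocks of each sequence. Each step adds two periods along $\Si$.
\end{proof}

The number of periods along $\Si$ grows with $N$, and we have to accommodate them in a fixed manifold. Let $s$ be the outward normal coordinate of $Q$ along $\Si$. In the half-plane $\{(s,t):s\ge0\}$ let ${\mathbb D}_m$ be the half-disk of radius $m$ about the origin. The products of $\Si$ with the semicircles of positive integer radius are the {\em rungs}. We straighten the semicircles near their ends, so that the radial shift by 1 equals $t\mapsto t\pm1$ near $s=0$.

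\begin{defn}
A {\em ladder} consists of:

(a) a structure with holes on $\Si\times\{s\ge0\}$ which agrees with that of $\tilde Y\times\R$ along $s=0$, and is invariant under the radial shift outside $\Si\times{\mathbb D}_1$;

(b) an $\eta/2$-chain, invariant in the same way, which comes from infinity, crosses each rung once in a conformal cross-section, contains all the holes in its cores, and ends in a spike inside $\Si\times{\mathbb D}_1$.

The {\em cost} of the ladder is the number of blocks between consecutive rungs.
\end{defn}

\begin{prop}\label{ladder}
One can choose $Q$ and the $k$ lifts of $D_1$ so that:

(1) $V$ embeds in an $n$-dimensional 1-handlebody by a map which induces an isomorphism of fundamental groups;

(2) the structure is untwisted over $\Si$;

(3) there is a ladder of cost less than $k$.
\end{prop}
\begin{proof}
First we construct some ladder, assuming (2). The formal structure at $s=t=0$ extends to one on $\Si\times\{s\ge0\}$ which is independent of $s$ and $t$. After rescaling the angular direction, it is invariant under the radial shift. By (2), a periodic homotopy makes it agree with the structure of $\tilde Y\times\R$ along $s=0$. Apply Lemma \ref{hirsch} to the quotient by the shift, keeping the holes off the rung, and then to $\Si\times{\mathbb D}_1$. Flatten a small disk in the rung, use its two sides as an entrance and an exit, and apply Lemma \ref{chains}. It remains to control the cost.

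Let $n=3$. Fix a small disk in $Y^\circ$. Let $Q$ be a connected $k$-fold cover of $Y$ with one lift of this disk removed. Then $V$ is a handlebody, and (2) follows from Proposition \ref{plug}(3). The ladder does not depend on $k$, so (3) holds for large $k$.

Let $n=4$. By Agol's theorem \cite{A}, every closed hyperbolic 3-manifold has a finite cover which fibers over the circle. Passing to the corresponding cover of $Y$, we assume that $Y_0$ fibers, with connected fiber $S$. Choose a closed curve $\gamma$ which is transverse to the fibers and meets each once. We may assume that $S\cup\gamma\subset Y^\circ$. By Proposition \ref{plug}(3) the structure is untwisted over a neighborhood of $S\cup\gamma$. We fix one contracting homotopy there and use its lifts throughout.

Let $T$ be the boundary of a thin tube around $\gamma$. Construct a periodic structure with holes as above, with $T$ in place of $\Si$. Keep the holes off the rung and off the hypersurface lying over the circle $T\cap S$. Cutting the quotient along these two hypersurfaces gives a compact piece $\Theta$. By Lemma \ref{chains} there are two chains in $\Theta$ which contain all its holes and run in opposite directions between matching cross-sections on the two faces over $T\cap S$. Let $C_1$ be their total length.

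Take a characteristic subgroup of $\pi_1(S)$ of finite index $d>C_1$. Together with $\gamma$ it generates the fundamental group of a $d$-fold cover of $Y_0$, with connected fiber $S'$, in which $\gamma$ has a homeomorphic lift. In the infinite cyclic cover $S'\times\R$ take $S'\times[0,L]$, and remove the tube over this one lift. The result is a handlebody. Let $Q$ be the corresponding part of the cover of $Y$, with the corners rounded. It contains $k=dL$ lifts of $D_1$, and (2) holds.

The manifold $E$ is obtained from a handlebody by removing balls and taking connected sums with copies of $S^1\times S^2$. So it embeds, inducing an isomorphism on $\pi_1$, in the boundary of a 4-dimensional 1-handlebody. This gives (1).

The surface $\Si$ is a row of $L-2$ copies of the annulus $T\setminus S$, with two end pieces which do not depend on $L$. Use copies of $\Theta$ over the annuli, and extend the structure over the end pieces by Lemma \ref{hirsch}. Let the chain enter over one end piece, run along the row, turn around over the other end piece, and return. Its cost is at most $C_1L+C_2$, where $C_2$ does not depend on $L$. This is less than $dL$ when $L$ is large.
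\end{proof}

Note that nothing constructed so far depends on $M$ or $\rho$.

\section{Proof of Theorem \ref{main}}

By Lemma \ref{formal}, we may assume that $M$ has a formal structure with holonomy $\rho$. Fix $V$ and a ladder as in Proposition \ref{ladder}.

We first deform the holonomy $\rho_0$ of $V$. The group $\pi_1(V)=\pi_1(E)$ is free and $\rho$ has dense image. Hence there is a homomorphism $\phi:\pi_1(E)\to\pi_1(M)$ such that $\rho\circ\phi$ is as close to $\rho_0$ as we wish. On the underlying smooth bundle over $E$ choose a flat connection with holonomy $\rho\circ\phi$ which is $C^\infty$-close to the old one. We can take the two connections to be equal on finitely many small balls, namely those under the mouths, under the cross-section of the chain in the rung, and under the final spike.

The flat bundles on $P\times S^1$, on the copies of $H$ and on the ladder are pulled back from a neighborhood of $E$. On these pieces we keep the sections and change the connection. By compactness and periodicity, genuine structures remain genuine and the $\eta/2$-chain remains an $\eta$-chain.

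At each mouth the new holonomy $g_j'$ along $\gamma_j$ lies in $O_j$. Define the structure along $\D X_j$ as in Section \ref{absorb}, using the deformed pieces and the block $b_j'$ of Lemma \ref{round}. It is close to the old one, so a cut-off function extends it over $X_j$. Only finitely many pieces are involved. Therefore, for one choice of $\phi$, Proposition \ref{eat} holds with the blocks $b_j'$ for all $N$.

For $m\ge1$ put $N=k(m+1)$. Give $\D V$ the structure $\sigma_N$, which extends formally over $V$ by Proposition \ref{ladder}(2). The side over $\Si$ has $2km+2k+1$ periods. Attach to it $k$ copies of the part $\Si\times{\mathbb D}_m$ of the ladder, along disjoint integer intervals of length $2m$. We arrange the intervals so that the $k+1$ gaps have positive lengths independent of $m$. Call the result $V_m$. It is diffeomorphic to $V$. Since the ladder is periodic, there is a diffeomorphism $V_1\to V_m$ which preserves the structure along the boundary.

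Attach an entrance $2D\times[0,1]$ to each mouth of $V_1$, and embed the result in $M$, inducing $\phi$. This is possible by Proposition \ref{ladder}(1). The manifold $V$ has a spine of dimension $n-2\le2$, and $\pi_2(\Phi)=0$. So the only obstruction to a homotopy between the formal structure of $V_1$ and that of $M$ lies in $H^1(V;\Z/2)$. We remove it by twisting the embedding along the 1-handles of the handlebody.

Lemma \ref{hirsch} now gives a structure with holes on the complement of $V_1$, which is connected. By Lemma \ref{chains}, join the $i$-th mouth to the chain of the $i$-th ladder, $i=1,\dots,k$, by disjoint $\eta$-chains which contain all the holes in this complement.

Now replace $V_1$ by $V_m$. This changes neither the manifold $M$ nor anything outside $V_1$. We obtain a structure with holes on $M\setminus V$, and $k$ disjoint $\eta$-chains which start at the mouths and end in spikes. By Proposition \ref{ladder}(3), all the holes lie in the first
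$$
C_0+(k-1)m
$$
cores of these chains, where $C_0$ does not depend on $m$. For $m\ge C_0$ this number is less than $N$. Follow each chain into its spike until its length is $N+1$, and apply Lemma \ref{round}.

We get $k$ disjoint cylinders $D\times[0,N]$ in $M$. They meet $V$ exactly in its mouths, contain all the holes, and are made of the blocks $b'_j$. Proposition \ref{eat} fills the union of $V$ and these cylinders with a structure which agrees with the outside one along the boundary. The result is a flat conformal structure on $M$. The filled region has a spine of codimension at least 2, so every loop in $M$ is homotopic into its complement. Hence the holonomy is $\rho$. \qed

\begin{proof}[Proof of Corollary \ref{four}]
The group $G$ has a dense subgroup with two generators \cite{Kur}. A representation which factors through $F_2$ has $w_2=0$, so Theorem \ref{main} applies. The manifolds in (1) and (2) are spin and have signature zero, and their fundamental groups map onto $F_2$.
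\end{proof}

\begin{proof}[Proof of Corollary \ref{three}]
We need representations $\pi_1(M_i)\to Spin(4,1)$ whose images $\Gamma_i\subset G$ generate a dense subgroup. A subgroup of $G$ with no fixed point in $S^3$ and no invariant proper totally geodesic subspace in ${\mathbb H}^4$ is discrete or dense \cite{CG}.

If $H_1(M_i)$ is annihilated by 2, then $\pi_1(M_i)$ has an irreducible representation in $SL(2,\C)$, by \cite[Theorem 9.4]{Ze} and \cite[Theorem 1.2]{GSZ}. Otherwise it has a cyclic quotient of order at least 3. A finitely generated irreducible elementary subgroup of $SL(2,\C)$ is bounded or of dihedral type, and in both cases it embeds in $SU(2)$. So we may assume that each $\Gamma_i$ is of one of two types:

(a) it is a nonelementary subgroup of $PSL(2,\C)$;

(b) it contains an isoclinic rotation $a_i$ of order greater than 2, coming from either factor $SU(2)$ of $Spin(4)$, as we choose.

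Such a rotation has one fixed point in ${\mathbb H}^4$. Its other invariant proper subspaces are the planes through this point which are complex for a complex structure $J_i$. Neither $a_i$ nor $a_i^2$ fixes a point of $S^3$. We also recall that two loxodromic elements with exactly one common fixed point generate a nondiscrete group.

If both groups have type (a), conjugate them so that each contains a loxodromic element fixing $\infty$. Let $y_i$ be its other fixed point and $z_i$ a third limit point of $\Gamma_i$. Conjugating $\Gamma_2$ by a Euclidean motion, we make $y_1,z_1,y_2,z_2$ noncoplanar. The group generated is then dense.

If $\Gamma_1$ has type (a) and $\Gamma_2$ has type (b), take a loxodromic $\gamma\in\Gamma_1$ with fixed points $x,y$. Conjugate $\Gamma_2$ so that $a_2x=y$ and the $a_2$-invariant circle through $x$ misses some limit point of $\Gamma_1$. There is no invariant proper subspace, and $\gamma$ and $a_2\gamma a_2^{-1}$ have exactly one common fixed point.

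If both groups have type (b), take them from opposite factors, and choose a tangent vector $v$ with $J_1v\ne\pm J_2v$. Conjugate $\Gamma_2$ by a short translation in the direction $v$. An invariant subspace is tangent to $v$, $J_1v$ and $J_2v$ and is $J_1$-complex, so it is all of ${\mathbb H}^4$. By the Margulis lemma the group is not discrete.
\end{proof}

Kapovich \cite{K} showed that every finitely presented group is a free factor in the fundamental group of a compact complex 3-manifold with a complex-projective structure. Theorem \ref{main} shows that the other factor can always be taken to be $F_2$.

\begin{cor}
Every finitely presented group which maps onto $F_2$ is the fundamental group of a closed conformally flat 4-manifold, and of a compact complex 3-manifold with a complex-projective structure.
\end{cor}
\begin{proof}
Spin surgeries on circles in a connected sum of copies of $S^1\times S^3$ produce a spin 4-manifold of signature zero with the given fundamental group. It is conformally flat by Corollary \ref{four}.  Its twistor space is an $S^2$-bundle over it and carries a complex-projective structure, as in \cite{K}.
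\end{proof}

\end{document}
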